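\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbf H^3}
\newcommand{\e}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cal}{\mathcal}

\begin{document}

\title{Finite covers, mapping degrees and the hyperbolic volume of $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth of hyperbolic representation volumes in finite covers. Let $N$ be a closed oriented $3$-manifold. The volumes of the representations $\pi_1\wt N\to{\rm PSL}(2;\C)$, divided by the degree of the finite cover $\wt N\to N$, are dense in $[0,\mu_3\|N\|]$. Here $\|N\|$ is the simplicial volume and $\mu_3$ is the volume of the regular ideal tetrahedron.

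This follows from a sharp form of virtual domination. If $\|N\|>0$ and $P$ is any closed oriented $3$-manifold, then the supremum of $\deg f/[\wt N:N]$, over all maps $f$ from finite covers $\wt N$ to $P$, equals $\|N\|/\|P\|$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N$ be a closed oriented $3$-manifold and let $G={\rm PSL}(2;\C)={\rm Iso}_+\Hy$. Given a representation $\rho\colon\pi_1N\to G$, pull back the volume form of $\Hy$ by an equivariant map from the universal cover of $N$, and integrate over $N$. The absolute value of the integral is the volume $\vol(N,\rho)$. Write $\|N\|$ for the Gromov simplicial volume and $\mu_3$ for the volume of the regular ideal tetrahedron. The following facts are classical; see \cite{BG,Gr,Re,So,Th}.

\begin{theorem}\label{basic}
Let $M$ and $N$ be closed oriented $3$-manifolds.

(1) The function $\rho\mapsto\vol(N,\rho)$ takes finitely many values. Its maximum $HV(N)$ is at most $\mu_3\|N\|$, with equality when $N$ is hyperbolic.

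(2) The number $\mu_3\|N\|$ is the total volume of the hyperbolic pieces of the prime summands of $N$.

(3) A map $f\colon M\to N$ satisfies $\vol(M,\rho\circ f_*)=|\deg f|\vol(N,\rho)$ and $\|M\|\ge|\deg f|\,\|N\|$. The last inequality is an equality for coverings.
\end{theorem}

The invariant $HV$ is not multiplicative under coverings. Derbez and Wang \cite{DW} found manifolds with $\|N\|>0$ and $HV(N)=0$. They also proved that a finite cover has positive $HV$ when $N$ has a hyperbolic piece whose non-separating boundary tori all face Seifert pieces. Derbez, Liu and Wang \cite{DLW} removed the condition on the tori. Their construction gives no control of the covering degree, and they asked for the growth of $HV$ in finite covers \cite[Problem 8.1]{DLW}. We study this problem together with its counterpart for mapping degrees.

\begin{question}\label{Q}
Let $\wt N$ range over the finite covers of $N$.

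(1) How large can $HV(\wt N)/[\wt N:N]$ be?

(2) Given a closed oriented $3$-manifold $P$, how large can $\deg f/[\wt N:N]$ be for a map $f\colon\wt N\to P$?
\end{question}

Theorem \ref{basic} gives the upper bounds $\mu_3\|N\|$ and $\|N\|/\|P\|$. We prove that both are always sharp when $\|N\|>0$.

\subsection{Volumes of finite covers}
By \cite{DLW}, the supremum in Question \ref{Q} (1) is positive when $\|N\|>0$. Derbez, Liu, Sun and Wang \cite{DLSW} suggested that the growth of $HV$ might be governed by the simplicial volume. Our first result confirms this.

\begin{theorem}\label{volumes}
For every closed oriented $3$-manifold $N$, the set
$$\left\{\frac{\vol(\wt N,\rho)}{[\wt N:N]}\ :\ \wt N\to N\text{ a finite cover},\ \rho\colon\pi_1\wt N\to G\right\}$$
is dense in $[0,\mu_3\|N\|]$. In particular
$$\sup_{\wt N}\frac{HV(\wt N)}{[\wt N:N]}=\mu_3\|N\|.$$
\end{theorem}

The ratio $HV(\wt N)/[\wt N:N]$ does not decrease on passing to a further cover. So the covering property, which fails for $HV$, holds in the limit.

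\begin{corollary}
Let $(N_i)$ be a sequence of finite covers of $N$ such that each finite cover of $N$ is covered by all but finitely many $N_i$. Then $HV(N_i)/[N_i:N]$ tends to $\mu_3\|N\|$.
\end{corollary}

Thus the limit depends only on the hyperbolic pieces, and not on how they are glued. By contrast, Kalfagianni, Marasinghe and Wong \cite{KMW} recently proved that $HV(N)<\mu_3\|N\|$ for every union of two hyperbolic knot exteriors.

\subsection{Degrees of maps from finite covers}
Sun \cite{Su1} proved that a closed hyperbolic $3$-manifold has finite covers mapping with non-zero degree to any given $P$. Degree one was obtained by Liu and Sun \cite{LS}, and then by Sun \cite{Su2} for every $N$ with $\|N\|>0$. Using work of Gaifullin \cite{Ga}, a quantitative statement was proved in \cite{DLSW}: for hyperbolic $N$ there is a constant $c(N)$ such that, for all $P$ and $\e>0$, some map $f\colon\wt N\to P$ satisfies
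\begin{equation}\label{DLSW}
0<\|\wt N\|\le c(N)\,|\deg f|\,(\|P\|+\e).
\end{equation}
We show that one can take $c(N)=1$, and that $N$ need not be hyperbolic.

\begin{theorem}\label{degrees}
Let $N$ and $P$ be closed oriented $3$-manifolds with $\|N\|>0$. Then
$$\sup\left\{\frac{\deg f}{[\wt N:N]}\ :\ \wt N\to N\text{ a finite cover},\ f\colon\wt N\to P\right\}=\frac{\|N\|}{\|P\|},$$
where the right side is $+\infty$ if $\|P\|=0$.
\end{theorem}

\begin{remark}
The supremum is not a maximum in general. If $N$ and $P$ are hyperbolic, a map attaining it is homotopic to a covering \cite[Theorem 6.4]{Th}, so $N$ and $P$ are commensurable. Our proof gives no useful bound on the covering degree needed for a given error.
\end{remark}

\subsection{Cutting and gluing}
Suppose that $N$ and $P$ are hyperbolic. A piece of a cover of $N$ with free fundamental group has no relation to respect. So finite covers of it map to $P$ in a way which imitates a local isometry. We cut a cover of $N$ so that such pieces fill almost all of it and have very small boundary. Then any way of gluing their maps has almost maximal degree, because geodesic simplices have bounded volume.

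The difficulty is to glue at all. We cover the boundary of each free piece by sets of three colors, each with trivial holonomy. The gluing condition then only concerns the distribution of the shapes of certain triangles. Nearly ideal triangles all look alike, so the condition almost holds, and a small correction makes it hold exactly.

Several ideas are borrowed. The gluing is modelled on Gaifullin's realization of cycles \cite{Ga} and on Agol's inductive gluing along walls \cite{Ag}. The covers are built from Scott's reflection trick \cite{Sc} and the canonical completion of Haglund and Wise \cite{HW}. We use Thurston's smearing \cite{Th}, and we replace measures by finite covers over free groups as Bowen does in \cite{Bo}. Virtual fibering plays a related role in the computation of the stable integral simplicial volume \cite{FLPS}. The Dehn filling of characteristic covers comes from \cite{DW}.

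\subsection{Organization of the paper}
Section 2 contains the $3$-manifold topology and states the main technical result, Proposition \ref{main}, which concerns certain hyperbolic groups. Section 3 collects what we need on cube complexes. Sections 4 and 5 carry out the cutting and the gluing, and Section 6 proves Proposition \ref{main}. Theorems \ref{degrees} and \ref{volumes} are deduced in Section 7.

Manifolds in our statements are connected, but covers built in the proofs may not be. This is harmless: a degree or a signed volume, divided by the covering degree, is a weighted average of the same ratios for the components.

\section{Topology and geometry of 3-manifolds}

\subsection{Admissible groups}
Let $\Gamma$ be the fundamental group of a finite graph of groups. Call it \emph{admissible} if:
\begin{itemize}
\item each vertex group is finitely generated free or is a torsion-free cocompact lattice in $G$, and at least one is a lattice;
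\item each edge group is trivial or infinite cyclic;
\item the stabilizers of two distinct edges of the Bass--Serre tree intersect trivially.
\end{itemize}
Let $\alpha(\Gamma)\in H_3(\Gamma;\Z)$ be the sum of the fundamental classes of the lattice vertex groups, and let $V(\Gamma)$ be the sum of their covolumes. A subgroup $\wh\Gamma$ of finite index is again admissible. The class $\alpha(\wh\Gamma)$ is the transfer of $\alpha(\Gamma)$, and $V(\wh\Gamma)=[\Gamma:\wh\Gamma]V(\Gamma)$.

\begin{lemma}\label{filling}
Let $N$ be closed, oriented and irreducible with $\|N\|>0$, and let $\e>0$. There are a finite cover $N'$ of $N$, an admissible group $\Gamma$ with $V(\Gamma)\ge(1-\e)\mu_3\|N'\|$, and a map $N'\to K(\Gamma,1)$ sending $[N']$ to $\alpha(\Gamma)$.
\end{lemma}

\begin{proof}
If $N$ is hyperbolic, take $\Gamma=\pi_1N$. Otherwise we may assume, after a finite cover, that the geometric decomposition is along tori and that each Seifert piece is $F\times S^1$ with $F$ of positive genus \cite[Section 2.1]{DLW}. Choose a slope on each torus adjacent to a hyperbolic piece, taking the fiber if the other side is Seifert. For arbitrarily large $q$ there is a finite cover $N'\to N$ in which every torus over a decomposition torus corresponds to the subgroup $q\Z^2$; see \cite{He} and \cite[Proposition 4.2]{DLW}.

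Fill a hyperbolic piece $Q$ of $N$ along $q$ times the chosen slopes. For large $q$ this gives a hyperbolic orbifold, singular along the cores, whose volume tends to $\vol Q$ \cite{Th}. If $Q'$ is a piece of $N'$ over $Q$, its filling $\wh Q'$ along the lifted slopes covers this orbifold. So $\wh Q'$ is a closed hyperbolic manifold in which the cores are disjoint simple closed geodesics.

A Seifert piece of $N'$ is again $F\times S^1$ with $F$ of positive genus. Cap off with disks the boundary curves of $F$ which do not face a hyperbolic piece. If the result is closed, replace it by a point. Call the outcome $\wh F$.

Form a graph of spaces with vertex spaces $\wh Q'$ and $\wh F$. A torus with a chosen slope contributes its quotient circle, attached to the corresponding cores or boundary curves. Any other torus contributes a point. The cores and the boundary curves give malnormal families, so the fundamental group $\Gamma$ is admissible. The natural maps $Q'\to\wh Q'$ and $F\times S^1\to\wh F$ extend over collars of the tori. The resulting map has degree one over each $\wh Q'$, so it sends $[N']$ to $\alpha(\Gamma)$. The volume estimate holds for large $q$.
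\end{proof}

\begin{lemma}\label{groups}
An admissible group $\Gamma$ is torsion-free and word-hyperbolic, its vertex and edge groups are quasiconvex, and $\dim\partial\Gamma\le2$. It has a finite index subgroup which is the fundamental group of a compact special cube complex. Any product of finitely many quasiconvex subgroups of $\Gamma$ is separable.
\end{lemma}

\begin{proof}
The splitting is acylindrical with cyclic edge groups, so $\Gamma$ is hyperbolic \cite{BF}. Cyclic subgroups are quasiconvex, hence so are the vertex groups. The cohomological dimension is at most $3$, so $\dim\partial\Gamma\le2$ by \cite{BM}. A hyperbolic group is virtually compact special if and only if it has a quasiconvex virtual hierarchy \cite[Theorem 13.3]{Wi}, \cite{Ag}. The vertex groups have this property \cite{Ag}, and therefore so does $\Gamma$. Quasiconvex subgroups are then separable \cite{HW}, and so are their products \cite{Mi}.
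\end{proof}

Fix a closed oriented hyperbolic manifold $\Lambda\bs\Hy$, and let $\omega\in H^3(\Lambda;\R)$ be the class of its volume form. Sections 3 to 6 prove the following.

\begin{proposition}\label{main}
Let $\Gamma$ be admissible and $\e>0$. There are a finite index subgroup $\wh\Gamma$ and a homomorphism $\theta\colon\wh\Gamma\to\Lambda$ such that
$$\langle\theta^*\omega,\alpha(\wh\Gamma)\rangle\ge(V(\Gamma)-\e)\,[\Gamma:\wh\Gamma].$$
\end{proposition}

\subsection{Free subgroups with large convex cores}
Fix a point $o\in\Hy$.

\begin{lemma}\label{cores}
A torsion-free cocompact lattice $\Delta<G$ contains free convex cocompact subgroups $F_n$, with convex cores $C_n=F_n\bs\wt C_n$, such that:

(1) the number of $F_n$-orbits in $\Delta o\cap\wt C_n$, divided by $n$, tends to infinity;

(2) $\partial C_n$ is covered by $O(n)$ balls of radius one.
\end{lemma}

\begin{proof}
By \cite{Ag}, a finite index subgroup of $\Delta$ is fibered. Let $\pi$ be the fiber group. Choose an epimorphism $\chi\colon\pi\to\Z$, and generators $t,a_1,\dots,a_k$ of $\pi$ with $\chi(t)=1$ and $\chi(a_i)=0$. Put
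$$F_n=\langle\, t^ja_it^{-j}:1\le i\le k,\ 0\le j\le n\,\rangle.$$
This group has infinite index in $\pi$. So it is free, of rank $O(n)$, and it is convex cocompact by \cite{SS}.

(1) The limit set of $\pi$ is the whole sphere, and hence so is that of its normal subgroup $\ker\chi$. Therefore the convex hulls of the limit sets of the groups $\langle t^ja_it^{-j}:|j|\le n_0\rangle$ exhaust $\Hy$ as $n_0\to\infty$. Let $B\subset\Delta$ be a finite set of elements in distinct cosets $\pi b$; it can be as large as we like. For some $n_0$, the set $\wt C_n$ contains $t^jbo$ whenever $b\in B$ and $n_0\le j\le n-n_0$. These points are distinct modulo $\ker\chi$, which proves (1).

(2) For large $n$ the core has interior. Its boundary is then intrinsically a hyperbolic surface \cite{Th}, of area $4\pi(\operatorname{rank}F_n-1)=O(n)$. Fix $\e_0<1$ smaller than the systole of $\Delta\bs\Hy$. The points of $\partial C_n$ with injectivity radius at least $\e_0/2$ are covered by $O(n)$ unit balls.

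To treat the other points, take the $F_n$-orbit of the segments $[t^jo,t^{j+1}o]$ for $0\le j<n$ and $[t^jo,t^ja_io]$ for $0\le j\le n$. Let $\Theta$ be its nearest point projection to $\wt C_n$. This set is connected, it accumulates at every limit point, and its quotient has length $O(n)$.

A remaining point of $\partial C_n$ lies on an essential simple loop of length less than $\e_0$. This loop lifts to a simple closed curve in $\partial\wt C_n$. The union of $\wt C_n$ and the limit set is a closed ball. On its boundary sphere the curve has limit points on both sides, since it is essential in $\partial\wt C_n$. Hence every singular disk spanning the curve in $\wt C_n$ meets $\Theta$. Coning from a point of the curve gives such a disk, of diameter at most $\e_0$. So our point lies within $\e_0$ of the image of $\Theta$, and (2) follows.
\end{proof}

\subsection{Domination by hyperbolic manifolds}
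The next lemma reduces Theorem \ref{degrees} to hyperbolic targets.

\begin{lemma}\label{target}
For every closed oriented $3$-manifold $P$ and $\e>0$, there are a closed oriented hyperbolic manifold $P'$ and a map $f\colon P'\to P$ with $\|P'\|\le\deg f\,(\|P\|+\e)$.
\end{lemma}

\begin{proof}
Let $P_1,\dots,P_r$ be the prime summands of $P$, and let $\delta>0$. Each $P_j$ receives a map of degree $k_j>0$ from a surface bundle $B_j$, with fiber $S_j$ of genus at least $2$, such that $\|B_j\|\le k_j(\|P_j\|+\delta)$. If $\|P_j\|>0$, take a fibered finite cover \cite{Ag,PW}. If $\|P_j\|=0$, use \eqref{DLSW} and then pass to a fibered cover of the source. After taking cyclic covers, all $k_j$ have a common value $k$.

Let $B_j^n$ be the $n$-fold cyclic cover of $B_j$. Adding a fixed number of summands $S^1\times S^2$ to $B_j^n$, we can make its map to $P_j$ surjective on $\pi_1$ without changing the degree $nk$. Maps which are $\pi_1$-surjective and have a common degree can be combined into a map of that degree between the connected sums \cite{RW}. So, for some $g$ independent of $n$, the manifold
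$$U_n=B_1^n\#\cdots\#B_r^n\,\#\,g(S^1\times S^2)$$
maps to $P$ with degree $nk$.

Each $U_n$ is obtained by gluing in pairs the boundary components of the fixed manifold $(S_1\times I)\#\cdots\#(S_r\times I)\#g(S^1\times S^2)$. By Myers \cite{My}, the latter contains a knot whose exterior $E$ is irreducible, boundary-irreducible, atoroidal and anannular. These properties survive gluing along closed surfaces of genus at least $2$. So the exterior $E_n$ of the knot in $U_n$ is hyperbolic.

Choose a real fundamental cycle of $B_j$ of norm at most $\|B_j\|+\delta$. Lift it to a chain $z$ in the infinite cyclic cover $S_j\times\R$, with deck transformation $\tau$. Then $\partial z=\tau b-b$, where $b=b_0+\partial c$ and $b_0$ is a fundamental cycle of $S_j\times\{0\}$. The chain $\sum_{i=0}^{n-1}\tau^iz-\tau^nc+c$ has boundary $\tau^nb_0-b_0$. It retracts to a relative fundamental cycle of $S_j\times[0,n]$. A fixed relative fundamental cycle of $E$ completes these chains, so
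$$\|E_n,\partial E_n\|\le n\sum_j(\|B_j\|+\delta)+O(1)\le nk(\|P\|+2r\delta)+O(1).$$

Fill $E_n$ along a large multiple of the meridian. We get a hyperbolic orbifold with underlying space $U_n$ and volume less than $\vol E_n$. A manifold cover $P'$ of degree $d$ maps to $P$ with degree $dnk$, and $\|P'\|\le d\,\|E_n,\partial E_n\|$. Now take $\delta$ small and $n$ large.
\end{proof}

\section{Cube complexes and partial actions}

\subsection{Conventions}
We refer to \cite{Ha,HW,Wi} for CAT(0) cube complexes, whose hyperplanes we call \emph{walls}. On the vertex set we use the combinatorial metric $d$, and also the path metric $d_\infty$ in which distinct vertices of a cube are at distance one. The distance $d_\infty(u,v)$ is the largest number of pairwise disjoint walls separating $u$ from $v$. Geodesics and convexity refer to $d$.

A $d_\infty$-neighborhood of a convex set is convex. A vertex $v$ has a unique nearest point in a convex set, its \emph{gate}, which lies on a geodesic from $v$ to any point of the set. In a locally finite cocompact hyperbolic cube complex, the convex hull of a quasiconvex set lies within a distance of it which depends only on the quasiconvexity constant \cite{Ha}.

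Let $W$ be a right-angled Coxeter group with finite generating set $S$. We identify $W$ with the vertex set of its Davis complex. Put $|w|=d(1,w)$, and call $\hgt w=d_\infty(1,w)$ the \emph{height}. Thus $\hgt w\le|w|\le|S|\hgt w$. A \emph{prefix} of $w$ is an element on a geodesic from $1$ to $w$. For $s,t\in S$ write $s\perp t$ if they are distinct and commute. For $a,b\in W$ write $a\perp b$ if $s\perp t$ for all letters $s$ and $t$ of reduced words for $a$ and $b$ respectively.

A \emph{partial $W$-set} is a set $A$ with, for each $s\in S$, an involution $a\mapsto as$ of a subset of $A$. We require that if $s\perp t$ and $as$, $at$ are defined, then $(as)t$ and $(at)s$ are defined and equal. Let $\partial A$ be the set of points at which some $s$ is undefined. Put $a*s=as$ if this is defined, and $a*s=a$ otherwise. Then:
\begin{equation}\label{defined}
\text{if $s\perp t$, then $t$ is defined at $a$ if and only if it is defined at $a*s$.}
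\end{equation}
It follows that $*$ is a right action of $W$ on $A$.

Think of $A$ as a graph labelled by $S$. If a word is read along a path, then so is any word obtained from it by commutations and cancellations, and the endpoints are the same. By Tits' solution of the word problem, the elements read from a base point therefore form a convex subset $\wt A\subset W$. If $A$ is connected, it is the quotient of $\wt A$ by the group of elements read along loops.

\subsection{Choice of a special cover}
In proving Proposition \ref{main} we may replace $\Gamma$ by a subgroup of finite index. For a compact cube complex $X$, let $S$ be its set of hyperplanes, and let $W$ be the right-angled Coxeter group in which two generators commute when they cross. Edges are labelled by $S$. Call an element of $W$ \emph{realizable} if it is read along a path in $X$.

\begin{lemma}\label{special}
After passing to a finite index subgroup, $\Gamma=\pi_1X$ for a compact non-positively curved cube complex $X$ with the following properties.

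(1) Hyperplanes are embedded and two-sided. The edges issuing from a vertex have distinct labels, and two of them span a square exactly when their labels commute.

(2) There is $m$ such that realizable elements $a\perp b$ satisfy $\min(|a|,|b|)\le m$.
\end{lemma}

Property (1) makes the vertex set $X^0$ a partial $W$-set, and embeds the vertex set of the universal cover $\wt X$ as a convex subset of $W$. In particular, if a product $ab$ is reduced and realizable, then $a$ and $b$ are realizable.

\begin{proof}
Property (1) holds in a finite cover of a compact special complex \cite[Section 3]{HW}, and it passes to further covers.

Since $\wt X$ is hyperbolic and walls are convex, a wall crossing two distant walls passes near the midpoint of a shortest path between them. So there are $L$ and $n_0$ such that two walls at distance at least $L$ are both crossed by at most $n_0$ walls. Choose $m_0$ so that every geodesic of length $m_0$ crosses two walls at distance at least $L$. Wall stabilizers are separable. So there is a finite index subgroup $\Gamma_1$ such that the walls crossing any geodesic of length $n_0+1$ lie in distinct $\Gamma_1$-orbits.

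We next find a normal subgroup $\Gamma_2$ of finite index in $\Gamma_1$ with the following property.
\begin{itemize}
\item[$(*)$] Let $\mathfrak v,\mathfrak v'$ be walls at distance at most $m_0$. If a $\Gamma_2$-orbit contains a wall crossing $\mathfrak v$ and a wall crossing $\mathfrak v'$, then the $\Gamma_1$-orbit containing it contains a wall crossing both.
\end{itemize}
There are finitely many pairs $(\mathfrak v,\mathfrak v')$ up to $\Gamma_1$. Fix one, with stabilizers $J,J'$ in $\Gamma_1$. There are finitely many $J$-orbits of walls crossing $\mathfrak v$, and finitely many $J'$-orbits of walls crossing $\mathfrak v'$. Consider two such orbits $J\mathfrak a$ and $J'h\mathfrak a$ with $h\in\Gamma_1$. The elements of $\Gamma_1$ carrying a wall of the first to a wall of the second form the set $J'h\operatorname{Stab}(\mathfrak a)J$. If this set contains $1$, some wall of $J\mathfrak a$ crosses both $\mathfrak v$ and $\mathfrak v'$. If not, it is separable by Lemma \ref{groups}, and we choose $\Gamma_2$ to miss it. This gives $(*)$.

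Let $X=\Gamma_2\bs\wt X$. Suppose that $a\perp b$ are realizable, with $|a|\ge m_0$ and $|b|>n_0$. A geodesic labelled $a$ crosses walls $\mathfrak v,\mathfrak v'$ at distance between $L$ and $m_0$. By $(*)$, the letters of $b$ lie in at most $n_0$ orbits of $\Gamma_1$. This contradicts the choice of $\Gamma_1$.
\end{proof}

We fix $X$, $W$ and $m$ from now on. Geodesics of $\wt X$ are uniform quasigeodesics for the hyperbolic metric $d_\infty$. So there is $C_0$ such that
\begin{equation}\label{morse}
\hgt(ab)\ge\hgt a+\hgt b-C_0\qquad\text{if $ab$ is reduced and realizable.}
\end{equation}

\subsection{Three-colorings of spheres}
An \emph{$r$-chain} is a finite sequence whose consecutive terms are at distance at most $r$. Let $\cal R_R\subset W$ be the set of realizable elements of height $R$, with the metric $d$.

\begin{lemma}\label{coloring}
For every $r$ there is $D$ such that, for every $R$, the set $\cal R_R$ has a coloring by $0,1,2$ in which monochromatic $r$-chains have diameter at most $D$.
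\end{lemma}

\begin{proof}
First consider the $d_\infty$-sphere of radius $R$ about a vertex of $\wt X$. Give $\partial\wt X$ a visual metric based at that vertex, with parameter $a$. By Buyalo and Lebedeva \cite{BL}, its capacity dimension equals its topological dimension, which is at most $2$. This provides $\lambda$ such that, for all small $\tau$, the boundary has a $3$-coloring whose monochromatic $\tau$-chains have diameter at most $\lambda\tau$.

Each point $y$ of the sphere lies within bounded distance of a ray from the center, with endpoint $\xi(y)$ say. The Gromov products satisfy
$$\min\{R,(\xi(y)|\xi(y'))\}=R-\tfrac12d_\infty(y,y')+O(1).$$
Take for $\tau$ a large constant multiple of $e^{-a(R-r/2)}$, and give $y$ the color of $\xi(y)$. Then monochromatic $r$-chains have $d_\infty$-diameter at most $r+O(1)$. If $\tau$ is not small, then $R\le r/2+O(1)$ and any coloring has this property.

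The set $\cal R_R$ is a union of $|X^0|$ isometric copies of such spheres. We conclude with the usual argument for finite unions \cite{BD}. Suppose $A_1$ is colored so that monochromatic $r$-chains have diameter at most $D_1$. Color $A_2\setminus A_1$ so that monochromatic $(D_1+2r)$-chains have diameter at most $D_2$. Then monochromatic $r$-chains in $A_1\cup A_2$ have diameter at most $D_2+2D_1+2r$.
\end{proof}

\section{Finite covers cut into free pieces}

\subsection{Partial actions with small boundary}

\begin{lemma}\label{sparse}
For every $\eta>0$ there is a non-empty finite partial $W$-set $K_0$ such that:

(1) $|\partial K_0|\le\eta|K_0|$;

(2) for $x\in X^0$ and $\kappa\in K_0$, let $H<\pi_1(X,x)$ be the group of elements whose label is read along a loop at $\kappa$. Then $H$ acts on the Bass--Serre tree of $\Gamma$ with trivial edge stabilizers and free vertex stabilizers.
\end{lemma}

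\begin{proof}
Let $\Delta$ be a lattice vertex group or a non-trivial edge group of the graph of groups. Choose a convex $\Delta$-cocompact set $\wt Z\subset\wt X^0$. By hyperbolicity, two convex sets preserved by a common non-trivial element are at uniformly bounded distance. So, after thickening $\wt Z$, it meets every convex set preserved by a non-trivial element of $\Delta$. The quotient $Z=\Delta\bs\wt Z$ is a finite connected partial $W$-set.

For any $\eta'>0$ there are a subgroup $F<\Delta$ and a convex $F$-cocompact set $\wt A\subset\wt Z$ with the following properties. The group $F$ is free, and it is trivial if $\Delta$ is cyclic. At most $\eta'|A|$ points of $A=F\bs\wt A$ are \emph{frontier points}, meaning that they come from vertices adjacent to $\wt Z\setminus\wt A$.

Indeed, if $\Delta$ is cyclic, take the convex hull of many consecutive translates of a fundamental domain. If $\Delta$ is a lattice, choose an equivariant quasi-isometry $\psi\colon\wt Z\to\Hy$ whose image contains $o$. Take $F=F_n$ from Lemma \ref{cores}, and let $\wt A$ be the convex hull of the preimage of a neighborhood of $\wt C_n$ of fixed large radius. Then $\psi(\wt A)$ lies within a distance of $\wt C_n$ which is bounded independently of $n$. Hence frontier points map uniformly close to $\partial C_n$. There are $O(n)$ of them, while $|A|/n\to\infty$.

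Let $K_\Delta$ be the set of sections $\kappa\colon Z\to A$ of the natural map $A\to Z$. Declare $\kappa s$ to be defined if $\kappa(z)s$ is defined for every $z$ at which $s$ is defined. In that case put
$$(\kappa s)(z*s)=\kappa(z)*s\qquad(z\in Z).$$
By \eqref{defined}, applied in $A$ and in $Z$, this makes $K_\Delta$ a partial $W$-set.

The fibers of $A$ over adjacent points of $Z$ differ in size by at most $\eta'|A|$. For small $\eta'$, each fiber thus has at least $|A|/(2|Z|)$ points. A section in $\partial K_\Delta$ passes through a frontier point, so $|\partial K_\Delta|\le2|Z|\eta'|K_\Delta|$. Let $K_0$ be the product of the sets $K_\Delta$, with $s$ defined when it is defined in every factor. Then (1) holds for small $\eta'$.

For (2), lift $x$ to $\wt X$. Let $\wt Y_0$ be the set of endpoints of the paths from this lift whose labels can be read from $\kappa$. It is convex and $H$-invariant, and each of its vertices $y$ carries a point $\kappa_y\in K_0$. Suppose $H\cap g\Delta g^{-1}\neq1$. Then $\wt Y_0$ meets $g\wt Z$ at some vertex $y$. Let $z\in Z$ be the image of $g^{-1}y$.

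For $h\in H\cap g\Delta g^{-1}$, a geodesic from $y$ to $hy$ lies in both convex sets. Its label is read along a loop at $z$, and also along a loop at $\kappa_y$. Evaluating the $K_\Delta$-coordinate of $\kappa_y$ at $z$, we see that the loop at $z$ lifts to a loop in $A$, based at a point independent of $h$. So $H\cap g\Delta g^{-1}$ lies in a conjugate of $F$. The other vertex groups of $\Gamma$ are already free.
\end{proof}

\subsection{Cuts and pieces}\label{cuts}
Let $K_0$ be a finite partial $W$-set and $R\ge1$ an integer. Write each component of $K_0$ as $H_0\bs\wt K_0$, with $\wt K_0$ convex in $W$. Let $\wt K$ be the $d_\infty$-neighborhood of $\wt K_0$ of radius $R$. The disjoint union of the quotients $H_0\bs\wt K$ is a partial $W$-set $K\supset K_0$, and
\begin{equation}\label{thick}
|K\setminus K_0|\le C(R)\,|\partial K_0|,
\end{equation}
where $C(R)$ depends only on $R$ and $W$. For $k\in\wt K$ with gate $k_0$ in $\wt K_0$, put $w(k)=k_0^{-1}k$. This element has height at most $R$, and it depends only on the image of $k$ in $K$.

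The action $*$ on $K$ defines a cover $X'\to X$ of degree $|K|$. Its vertex set is $X^0\times K$, and the edge labelled $s$ at $(x,k)$ leads to $(xs,k*s)$. By \eqref{defined}, the edges for which $ks$ is undefined are exactly those dual to a certain family of hyperplanes of $X'$. We call these hyperplanes \emph{cuts}. Removing all open cubes which meet a cut leaves a locally convex subcomplex $X'_0$. Its components are the \emph{pieces}. A piece is \emph{large} if it meets $X^0\times K_0$.

The vertex set of the universal cover $\wt Y$ of a large piece $Y$ is an intersection $\wt X^0\cap\wt K$ inside $W$, where $\wt X^0$ meets $\wt K_0$. Consequently the gate in $\wt K_0$ of a vertex $v\in\wt Y$ lies in $\wt X^0$, and $w(v)$ is realizable. Moreover $\pi_1Y$ is one of the groups $H$ in Lemma \ref{sparse} (2).

Suppose that each cut $\Sigma$ is given a non-empty \emph{type} $T(\Sigma)\subset\{0,1,2\}$. For a color $i$, take the vertices of $X'$ incident to an edge dual to a cut whose type contains $i$. Add all edges of $X'_0$ joining two such vertices. The components of this graph are the \emph{clusters of color $i$}. We use the same name for the components of their preimages in covers of $X'_0$.

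\begin{lemma}\label{types}
There is $R$, depending only on $X$, such that for every $K_0$ the cuts can be given types and a linear order with the following properties.

(1) If $\Sigma$ precedes $\Sigma'$ and crosses it, then $T(\Sigma)\supset T(\Sigma')$.

(2) In the universal cover of a large piece, every cluster is finite.
\end{lemma}

\begin{proof}
Number the elements of $S$ from $1$ to $n=|S|$. Put
$$C_1=m+n(m+C_0),\qquad r=2C_1(n+1)+1.$$
Let $D$ be given by Lemma \ref{coloring}, and put $D'=D+2C_1(n+1)$. Choose $R>D'+m$, and color $\cal R_R$ as in that lemma.

\emph{Step 1. An element of $W$ attached to each cut.}
Take an edge dual to a cut $\Sigma$, with label $s$, at a vertex $(x,k)$. Lift $k$ to $\wt K$, and consider the convex set $kW_s$, where $W_s$ is generated by the letters $t\perp s$. All shortest paths from $\wt K_0$ to $kW_s$ cross the same walls, and they represent the same element $p\in W$. This element is a prefix of $w(k)$. Moving along $\Sigma$ does not change the coset $kW_s$, up to $H_0$. So $p=p(\Sigma)$ depends only on $\Sigma$.

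Since $ks\notin\wt K$, there are $R+1$ disjoint walls separating $ks$ from $\wt K_0$. The last of them must be dual to the edge $[k,ks]$, and the others separate $kW_s$ from $\wt K_0$. Hence $\hgt p(\Sigma)=R$. Call $\Sigma$ \emph{realizable} if $p(\Sigma)\in\cal R_R$.

\emph{Step 2. If realizable cuts $\Sigma,\Sigma'$ cross, then $d(p(\Sigma),p(\Sigma'))\le C_1$.}
The elements $p=p(\Sigma)$ and $p'=p(\Sigma')$ are prefixes of a common $w(k)$. Write $p=qa$ and $p'=qa'$, where $q$ is their greatest common prefix. A wall between $q$ and $p$ crosses any wall between $q$ and $p'$, because $1,p,p',w(k)$ lie in the four quadrants. Thus $a\perp a'$. By Lemma \ref{special} we may assume $|a|\le m$. Then $\hgt q\ge R-m$, and \eqref{morse} gives $\hgt a'\le m+C_0$. So $|a|+|a'|\le C_1$.

\emph{Step 3. The types and the order.}
The non-realizable cuts come first, and have type $\{0,1,2\}$. The realizable cuts follow, by decreasing number of their label; ties are broken arbitrarily. If $\Sigma$ is realizable and its label has number $j$, let $T(\Sigma)$ be the set of colors occurring in $\cal R_R$ within distance $jC_1$ of $p(\Sigma)$. Crossing cuts have different labels, so Step 2 gives (1).

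\emph{Step 4. Clusters are finite.}
Let $c$ be a cluster of color $i$ in the universal cover $\wt Y$ of a large piece. For a vertex $v\in c$, choose an adjacent cut $\Sigma$ with $i\in T(\Sigma)$. Then $p(\Sigma)$ is a prefix of the realizable element $w(v)$. So $\Sigma$ is realizable, $\hgt w(v)=R$, and \eqref{morse} gives $d(p(\Sigma),w(v))\le nC_0\le C_1$. Hence $w(v)$ is within $C_1(n+1)$ of a point of $\cal R_R$ of color $i$.

Along an edge of $\wt Y$ with label $t$ there are two possibilities. Either the gate in $\wt K_0$ is unchanged, and $w(v)$ is multiplied by $t$ on the right. Or the gate moves along an edge labelled $t$, in which case $t\perp w(v)$ and $w(v)$ is unchanged. In particular, the points of color $i$ chosen along a path in $c$ form an $r$-chain. Fixing $v_0\in c$, we get $d(w(v),w(v_0))\le D'$ for all $v\in c$.

Let $q$ be the gate of $1$ in the $d_\infty$-ball of radius $D'$ about $w(v_0)$. It is a prefix of every $w(v)$ with $v\in c$. So it is realizable, and $|q|\ge R-D'>m$. Along a path in $c$, the gate in $\wt K_0$ moves only by letters $t\perp q$. The element leading from the gate of $v_0$ to the gate of $v$ is realizable, so by Lemma \ref{special} it has length at most $m$. Thus $c$ is bounded.
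\end{proof}

From now on $R$ is fixed as in Lemma \ref{types}. It is important that $R$ does not depend on $K_0$.

\section{Gluing principle}

By a \emph{flat bundle} we mean a principal right $\Lambda$-bundle. Points of one fiber, indexed by a set $T$, determine an element of $\Lambda\bs\Lambda^T$, which we call their \emph{shape}. Two non-empty tuples, possibly in different fibers, have the same shape exactly when an isomorphism of the fibers carries one to the other.

A \emph{decoration} of $X'$ consists of:
\begin{itemize}
\item a finite cover $E_0\to X'_0$ of constant degree;
\item a flat bundle over $E_0$;
\item for each color $i$, a parallel section $y_i$ over the clusters of color $i$ in $E_0$.
\end{itemize}
It is \emph{balanced} if there is a probability measure $\nu$ on $\Lambda\bs\Lambda^{\{0,1,2\}}$ with the following property. Let $v$ be a vertex of $X'$, and let $T$ be the set of colors of the clusters through $v$. Then the shape of $(y_i)_{i\in T}$, at a uniformly random point of $E_0$ over $v$, has as its law the marginal $\nu_T$.

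\begin{proposition}\label{gluing}
Given a balanced decoration, there are a finite cover $\wh X\to X'$ and a flat bundle over $\wh X$ with the following property. The part of $\wh X$ over $X'_0$ covers $E_0$ with constant degree, and the bundle there is the pull-back of the given one.
\end{proposition}

\begin{proof}
Let $\Sigma_1,\dots,\Sigma_l$ be the cuts, in the order of Lemma \ref{types}. Let $X'_j$ be obtained from $X'$ by removing the open cubes which meet $\Sigma_{j+1},\dots,\Sigma_l$. By induction we construct a finite cover $E_j\to X'_j$ of constant degree, with a flat bundle, such that:

(a) over $X'_0$, it covers $E_0$ with constant degree and carries the pulled back bundle, hence also the sections $y_i$;

(b) if $a\le j$ and $i\in T(\Sigma_a)$, then $y_i$ is parallel along the edges of $E_j$ which lie over edges dual to $\Sigma_a$.

Suppose $E_{j-1}$ is given, of degree $d$. The components of $X'_{j-1}$ are locally convex. So their fundamental groups, and the finite index subgroups of these, are quasiconvex in $\Gamma$ and hence separable. Therefore there is a finite cover $X''\to X'$ of constant degree such that $E_{j-1}$ pulls back to the trivial $d$-sheeted cover of the preimage $X''_{j-1}$ of $X'_{j-1}$.

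The complex $X''_j$ is obtained from $X''_{j-1}$ by attaching products $B\times[0,1]$ along $B\times\{0,1\}$, where each $B$ is connected and lies over $\Sigma_j$. Put $T=T(\Sigma_j)$. An edge of $B\times\{0\}$ is of one of two kinds. Either it lies over $X'_0$, and then it belongs to a cluster of each color in $T$. Or it is dual to an earlier cut crossing $\Sigma_j$, whose type contains $T$ by Lemma \ref{types}. In both cases the sections $y_i$, for $i\in T$, are parallel along its lifts.

So on each of the $d$ sheets over $B\times\{0\}$, the bundle is trivial and $(y_i)_{i\in T}$ has constant shape. By (a), these $d$ shapes are distributed according to $\nu_T$. The same holds over $B\times\{1\}$. Pair the sheets on the two sides so that the shapes agree. Join each pair by a copy of $B\times[0,1]$, and extend the bundle over it so that the sections $y_i$, $i\in T$, match. Doing this for every $B$ gives a cover $E_j$ of $X''_j$, and hence of $X'_j$, which satisfies (a) and (b). Finally take $\wh X=E_l$.
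\end{proof}

\section{Volume of representations of admissible groups}

It remains to find a balanced decoration which carries almost all the volume.

\subsection{Distributions of triangles}
In this subsection all measures are finite and compactly supported, and $\|\cdot\|$ denotes total variation. For $T\subset\{0,1,2\}$ put $\cal S_T=G\bs(\Hy)^T$, and write $\cal S=\cal S_{\{0,1,2\}}$. A point of $\cal S_T$ is determined by its mutual distances.

Let $\cal L$ be a finite simplicial complex whose vertices are colored by $0,1,2$, with adjacent vertices of different colors. A \emph{system} $\mu$ assigns to each simplex $\sigma$, with color set $T$, a signed measure $\mu_\sigma$ on $\cal S_T$. These measures are required to have the same total mass and to be compatible with marginals. Put $\|\mu\|=\max\|\mu_\sigma\|$. Taking marginals, a measure $\tau$ on $(\Hy)^{\cal L^0}$ defines a system $[\tau]$, and a measure $\nu$ on $\cal S$ defines a system $[\nu]$.

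\begin{lemma}\label{correction}
There is $C=C(\cal L)$ with the following property. For every system $\mu$ of total mass zero, there are positive measures $\tau$ on $(\Hy)^{\cal L^0}$ and $\nu$ on $\cal S$ such that
$$\mu+[\tau]=[\nu]\qquad\text{and}\qquad\|\tau\|\le C\|\mu\|.$$
\end{lemma}

\begin{proof}
Adding isolated vertices, we may assume that all three colors occur. It suffices to write $\mu=[\tau_0]$ for a signed measure with $\|\tau_0\|\le C\|\mu\|$. Indeed, let $\bar\tau$ be the sum of the images of $|\tau_0|$ under all color-preserving permutations of $\cal L^0$. By symmetry $[\bar\tau]$ has the form $[\nu]$, and $\tau=\bar\tau-\tau_0$ is positive.

\emph{Edges.}
Let $e=\{c,c'\}$ be an edge. Take points $p,q$ at distance $\ell$, with midpoint $z$. Consider the two configurations which send $(c,c')$ to $(p,q)$ and to $(q,q)$, and all other vertices to $z$. The difference of their Dirac masses induces $\delta_\ell-\delta_0$ on $e$, and zero on all other edges. Integrate against $\mu_e$, and subtract the resulting system from $\mu$. Doing this for each edge, we may assume that $\mu$ vanishes on all edges.

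\emph{Triangles.}
Let $t$ be a triangle of $\cal L$. Put the measure $\bigotimes_{i=0}^2(\delta_{p_i}-\delta_{q_i})$ on its three vertices, and send all other vertices to one point. The resulting system vanishes on every simplex except $t$. Call the measure it induces on $\cal S$ a \emph{cube}. We must write $\mu_t$ as an integral of cubes, against a measure of total variation $O(\|\mu_t\|)$.

Write $[p,q,r]$ for the Dirac mass on $\cal S$ of a triple, and call the triple \emph{degenerate} if two of its points coincide. Write $u\approx u'$ if $u-u'$ is the sum of an integral of cubes and a measure on degenerate triples, both with total variation bounded by an absolute constant. We claim that
\begin{equation}\label{triple}
[p,q,r]\approx0\qquad\text{for all }p,q,r\in\Hy.
\end{equation}
The constructions below depend in a Borel way on the triple, and stay bounded when the triple does. So \eqref{triple} can be integrated.

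The cube $(\delta_p-\delta_z)\otimes(\delta_q-\delta_z)\otimes(\delta_r-\delta_z)$ gives
\begin{equation}\label{cone}
[p,q,r]\approx[z,q,r]+[p,z,r]+[p,q,z].
\end{equation}
The cube $(\delta_p-\delta_q)\otimes(\delta_q-\delta_p)\otimes(\delta_r-\delta_p)$ gives $[p,q,r]\approx-[q,p,r]$, and similarly for the other transpositions. Together with \eqref{cone}, this shows that the boundary of any ordered $3$-simplex is $\approx0$.

For a non-collinear triple, apply \eqref{cone} with $z$ the incenter. Then apply it to each of the three new triangles, using the point where the incircle touches its outer side. As in Gerling's classical dissection, the six right triangles cancel in congruent pairs. Three collinear triples remain. So it suffices to treat triples on a geodesic, which we identify with $\R$.

Fix $a>0$. Put $g(u)=[0,a,a+u]$, and write $x'=x+a$. The triples $(x,y,z)$ and $(x',y',z')$ are congruent. The prism between them gives
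$$\Pi(x,y)+\Pi(y,z)\approx\Pi(x,z),\qquad\text{where }\Pi(x,y)=[x,x',y']-[x,y,y'].$$
A half-turn shows that $[x,y,y']=[y',x',x]\approx-[x,x',y']$. So $\Pi(x,y)\approx2g(y-x)$, and therefore $g(u)+g(v)\approx g(u+v)$. Also $g(a)=[2a,a,0]\approx-g(a)$, whence $g(u+a)\approx g(u)$. For $0\le b\le a$ we obtain
$$g(b)\approx\frac1a\int_0^a\bigl(g(b+u)-g(u)\bigr)\,du=\frac1a\int_0^b\bigl(g(u+a)-g(u)\bigr)\,du\approx0.$$
Up to order and congruence, every non-degenerate collinear triple has the form $[0,a,a+b]$ with $0<b\le a$. This proves \eqref{triple}.

Thus $\mu_t$ is an integral of cubes of the required size, plus a measure $\zeta$ on degenerate triples. The edge marginals of $\mu_t$ and of cubes vanish, hence so do those of $\zeta$. Let $\zeta_i$ be the part of $\zeta$ where the $i$-th point differs from the other two. View it as a measure on the distance $\ell>0$. The edge marginals give $\zeta_0+\zeta_1=\zeta_0+\zeta_2=\zeta_1+\zeta_2=0$, so every $\zeta_i$ vanishes. Since $\zeta$ has total mass zero, $\zeta=0$.
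\end{proof}

\subsection{Computing the volume}
Let $v(p_0,\dots,p_3)$ be the signed volume of a geodesic simplex, so that $|v|\le\mu_3$. Let $\Delta_1,\dots,\Delta_k$ be the lattice vertex groups of $\Gamma$. In the homogeneous bar complex, represent the fundamental class of each $\Delta_j$ by a finite integral combination of tuples $\sigma=(1,\delta_1,\delta_2,\delta_3)$ of elements of $\Delta_j$. Write $\sum a_\sigma\sigma$ for the sum of these combinations over all $j$.

Fix a vertex $\wt x\in\wt X$ over $x\in X$. A \emph{mark} is a pair $(\gamma,j)\in\Gamma\times\{1,\dots,k\}$, which we place at the vertex $\gamma\wt x$. A translate of a tuple $\sigma$ from $\Delta_j$ is regarded as a tuple of marks of index $j$. Marks descend to every cover of $X$, and $\sigma$ has one lift for each vertex over $x$.

Consider a finite cover of $X$ with a flat bundle. Choose for each mark a \emph{position}, that is, a point of the fiber over it. By parallel transport, a lift of $\sigma$ then has a shape $(\lambda_0,\dots,\lambda_3)\in\Lambda\bs\Lambda^4$. Its \emph{volume} is $v(\lambda_0o,\dots,\lambda_3o)$. If the cover is connected, with group $\wh\Gamma$ and holonomy $\theta$, then
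\begin{equation}\label{evaluate}
\langle\theta^*\omega,\alpha(\wh\Gamma)\rangle=\sum_\sigma a_\sigma\sum_{\text{lifts of }\sigma}(\text{volume of the lift}).
\end{equation}
Indeed, for each $j$ the positions form a $\theta$-equivariant map $\Gamma\to\Lambda$. Pulling back the volume cocycle by any such map gives a representative of $\theta^*\omega$.

Choose a $\Lambda$-equivariant Borel map $\beta\colon\Hy\to\Lambda$ whose fibers are bounded. Using the Haar probability measure, put
$$I(p_0,\dots,p_3)=\int_{\Lambda\bs G}v\bigl(\beta(gp_0)o,\dots,\beta(gp_3)o\bigr)\,dg .$$
Straight prisms show that $v(\beta(p_0)o,\dots,\beta(p_3)o)-v(p_0,\dots,p_3)$ is the coboundary of a bounded $\Lambda$-invariant Borel cochain. Averaging, we find that $I-v$ is the coboundary of a $G$-invariant cochain. With $I(\sigma)=I(o,\delta_1o,\delta_2o,\delta_3o)$, it follows that
\begin{equation}\label{smear}
\sum_\sigma a_\sigma I(\sigma)=V(\Gamma).
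\end{equation}

Call a lift of $\sigma$ to $X'$ \emph{interior} if it comes from four marks in the universal cover $\wt Y\subset\wt X$ of a large piece.

\subsection{Balanced decorations}

\begin{proposition}\label{decorate}
Let $K_0$ be as in Lemma \ref{sparse}, and let $\e'>0$. There are a balanced decoration of $X'$ and positions for the marks of $E_0$ with the following property. For every interior lift of a tuple $\sigma$, the average volume of its lifts to $E_0$ is within $\e'$ of $I(\sigma)$.
\end{proposition}

\begin{proof}
Let $Y$ be a large piece and $H=\pi_1Y$. By Lemma \ref{sparse}, $H$ is the free product of its stabilizers at suitable representatives of the vertex orbits in the Bass--Serre tree, and of a free group. In particular $H$ is free, and it is finitely generated since $Y$ is compact.

The clusters of $\wt Y$ are finite, so $H$ permutes them freely. They are the vertices of a colored simplicial complex $\cal L_Y$, whose simplices are the sets of clusters with a common vertex. This complex is locally finite and $H$-cocompact. By residual finiteness there is a finite index subgroup $H'<H$ such that $H'\bs\cal L_Y$ is simplicial. Let $\cal L$ be the disjoint union of these quotients over all large pieces. Let $\cal V_Y$ be the set of all clusters and marks of $\wt Y$. It is a free $H'$-set with finitely many orbits.

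\emph{Step 1. Geometric configurations.}
Choose representatives $\gamma$ of the double cosets $H\bs\Gamma/\Delta_j$ such that the groups $H\cap\gamma\Delta_j\gamma^{-1}$ are factors of the free product above. Define $\rho\colon H\to G$ on such a factor by $\rho(h)=\gamma^{-1}h\gamma\in\Delta_j<G$, and let $\rho$ be trivial on the other factors. Put
$$f(h\gamma\delta,j)=\rho(h)\delta o\qquad(h\in H,\ \delta\in\Delta_j).$$
This is a well defined $\rho$-equivariant map on marks. It sends each translate of a tuple $\sigma$ to a $G$-translate of $(o,\delta_1o,\delta_2o,\delta_3o)$.

Assign to the clusters $c$, equivariantly under $\rho$, geodesic rays $r_c$ in $\Hy$. Adjacent clusters lie in different orbits, so a generic choice gives them rays with different endpoints. For a large number $L$, choose times $t_c\in[L,2L]$ uniformly and independently, one for each $H'$-orbit of clusters. Put $f(c)=r_c(t_c)$. This defines a random $\rho$-equivariant map $f\colon\cal V_Y\to\Hy$ for each $Y$. The laws of the simplices form a system $\mu^L$ on $\cal L$.

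Let $\nu^L$ be the law on $\cal S$ of the triangle with side lengths $t_0+t_1$, $t_0+t_2$, $t_1+t_2$, where the $t_i$ are independent and uniform in $[L,2L]$. We claim that
\begin{equation}\label{close}
\|\mu^L-[\nu^L]\|\to0\qquad\text{as }L\to\infty.
\end{equation}
Let $\ell(t,t')$ be the distance between the points at times $t,t'$ on two rays with different endpoints. Then $\cosh\ell$ is a linear combination of the four functions $e^{\pm t\pm t'}$, and the coefficient of $e^{t+t'}$ is positive. So $\ell-t-t'$ converges to a constant in the $C^1$ sense as $t,t'\to\infty$.

For a triangle of $\cal L$, compose the map from times to side lengths with the inverse of the linear map $(t_i)\mapsto(t_i+t_j)$. On $[L,2L]^3$ the composite is $C^1$-close to a fixed translation. It is therefore injective, has Jacobian $1+o(1)$, and moves points a bounded distance. So it changes the uniform measure by $o(1)$ in total variation. For an edge which lies in no triangle, add a third ray and take a marginal. This proves \eqref{close}.

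\emph{Step 2. Exact balance.}
Lemma \ref{correction} gives positive measures $\tau$ and $\nu'$ with
$$\mu^L+[\tau]=[\nu^L+\nu'],$$
where $\|\tau\|\to0$ as $L\to\infty$. A point of $(\Hy)^{\cal L^0}$ defines an $H'$-invariant map $f\colon\cal V_Y\to\Hy$, if we send all marks to $o$. We now use the random map of Step 1 with probability $1/(1+\|\tau\|)$. Otherwise we use an invariant map drawn from $\tau/\|\tau\|$. The law of every simplex is then a marginal of one and the same probability measure on $\cal S$.

Choose $g\in\Lambda\bs G$ independently according to Haar measure, and consider
$$\Phi=\beta\circ g\circ f\in\Lambda\bs\Lambda^{\cal V_Y}.$$
The law of $\Phi$ is $H'$-invariant, since Haar measure is invariant under right translation. Its restriction to a finite set takes finitely many values, since all our measures have compact support. The law of $\Phi$ on a simplex depends only on the law of the corresponding point of $\cal S_T$. So these laws are marginals of one finitely supported probability measure $\nu$ on $\Lambda\bs\Lambda^{\{0,1,2\}}$, the same for all $Y$. The expected volume of an interior lift of $\sigma$ is $I(\sigma)/(1+\|\tau\|)$. Fix $L$ so that this is within $\e'/2$ of $I(\sigma)$.

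\emph{Step 3. Passing to finite covers.}
Fix a free basis of $H'$ and a set $\cal V^0$ of orbit representatives in $\cal V_Y$. Let $\cal U=B\cal V^0$, where $B$ is a ball about $1$ in $H'$ of positive radius. Take $B$ so large that $\cal U$ contains a representative of each $H'$-orbit of simplices and of interior lifts.

The law of $\Phi|_{\cal U}$ is a probability vector on a finite subset of $\Lambda\bs\Lambda^{\cal U}$. These vectors, for all $Y$, together with $\nu$, satisfy finitely many linear equations with integer coefficients:

(i) for each basis element $h$, the tuples $(\Phi(hu))_u$ and $(\Phi(u))_u$, indexed by $u\in\cal U\cap h^{-1}\cal U$, have the same law modulo $\Lambda$;

(ii) the law on each simplex in $\cal U$ is the corresponding marginal of $\nu$.

Rational points are dense in the polytope of probability vectors satisfying these equations. Choose a rational solution for which the expected volumes change by less than $\e'/2$.

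For each $Y$, realize the rational vector as the empirical law of a finite family of maps $\phi_a\colon\cal U\to\Lambda$, indexed by a set $\Omega$. By (i), for each basis element $h$ there are a permutation $a\mapsto ah$ of $\Omega$ and elements $\theta(a,h)\in\Lambda$ such that
$$\phi_a(hu)=\theta(a,h)\,\phi_{ah}(u)\qquad\text{whenever }u,hu\in\cal U.$$
Since $H'$ is free, these data extend to a right action on $\Omega$ and to a cocycle, with $\theta(a,hh')=\theta(a,h)\theta(ah,h')$. Define $\Phi_a\colon\cal V_Y\to\Lambda$ by
$$\Phi_a(hu)=\theta(a,h)\,\phi_{ah}(u)\qquad(h\in H',\ u\in\cal V^0).$$
Induction on word length shows that $\Phi_a=\phi_a$ on $\cal U$.

The $H'$-set $\Omega$ defines a finite cover of $H'\bs\wt Y$, and hence of $Y$. The cocycle defines a flat bundle over it. The maps $\Phi_a$ give parallel sections over the clusters, and positions for the marks. By construction, the shapes of simplices and the volumes of interior lifts have the laws prescribed by the rational solution.

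Over a piece which is not large, take a trivial cover with the trivial bundle. On each sheet let $(y_0,y_1,y_2)$ be a constant triple, and choose these triples so that their shapes are distributed according to the rational measure $\nu$. Place the marks there arbitrarily. Finally, take disjoint copies to equalize the degrees over the pieces. The resulting decoration is balanced by (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
The complex $X$, the radius $R$ and the chain $\sum a_\sigma\sigma$ are fixed. Let $\eta,\e'>0$, and take $K_0$ from Lemma \ref{sparse}.

The lifts of $\sigma=(1,\delta_1,\delta_2,\delta_3)$ to $X'$ are indexed by the points $\kappa\in K$. Fix paths from $\wt x$ to the three vertices $\delta_i\wt x$. The lift at $\kappa$ is interior if $\kappa\in K_0$ and the labels of these paths can be read from $\kappa$ in $K_0$. The number of $\kappa\in K_0$ for which this fails is at most $|\partial K_0|$ times the total length of the paths. By \eqref{thick}, the proportion of non-interior lifts is therefore at most $C'\eta$, where $C'$ does not depend on $\eta$.

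Apply Proposition \ref{decorate} and then Proposition \ref{gluing}, and pull the positions of the marks back to $\wh X$. Over an interior lift of $\sigma$, the average volume is within $\e'$ of $I(\sigma)$. Over any other lift it is within $2\mu_3$ of $I(\sigma)$. Sum \eqref{evaluate} over the components of $\wh X$ and divide by the degree of $\wh X\to X$. By \eqref{smear}, the result is at least
$$V(\Gamma)-(\e'+2\mu_3C'\eta)\sum_\sigma|a_\sigma|.$$
For small $\eta$ and $\e'$ this exceeds $V(\Gamma)-\e$. Some component of $\wh X$ then gives the required $\wh\Gamma$ and $\theta$.
\end{proof}

\section{Degrees and volumes of finite covers}

\begin{proof}[Proof of Theorem \ref{degrees}]
The upper bound is Theorem \ref{basic} (3). For the lower bound, suppose first that $P=\Lambda\bs\Hy$ is hyperbolic and $N$ is irreducible. Take $N'$ and $\Gamma$ from Lemma \ref{filling}, and then $\wh\Gamma$ and $\theta$ from Proposition \ref{main}. Let $\wh N\to N'$ be the pull-back of the cover corresponding to $\wh\Gamma$. The map $\wh N\to K(\wh\Gamma,1)$ sends $[\wh N]$ to $\alpha(\wh\Gamma)$. Composing with a map which induces $\theta$, we get $f\colon\wh N\to P$ with
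$$\frac{\deg f\cdot\mu_3\|P\|}{[\wh N:N']}\ge V(\Gamma)-\e\ge(1-\e)\mu_3\|N'\|-\e.$$
Since $\|N'\|=[N':N]\,\|N\|$ and $\e$ is arbitrary, the theorem follows in this case.

Next let $N$ be arbitrary, with $P$ still hyperbolic. Choose covers and maps as above for the prime summands of positive simplicial volume, and use constant maps on the other summands. Taking disjoint copies, we may assume that all these covers have the same degree. Homotope the maps so that they send to a base point the preimages of the balls used to form the connected sum. Remove these preimages and glue the boundary spheres in pairs. We obtain a cover of $N$ and a map to $P$ whose degree is the sum of the degrees. Simplicial volume is additive under connected sum, so the theorem holds in this case too.

Finally let $P$ be arbitrary. Apply the previous case to the hyperbolic manifold $P'$ of Lemma \ref{target}, and compose with $P'\to P$. This shows that the supremum is at least $\|N\|/(\|P\|+\e)$ for every $\e>0$.
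\end{proof}

\begin{proof}[Proof of Theorem \ref{volumes}]
The set lies in $[0,\mu_3\|N\|]$ by Theorem \ref{basic}, so we may assume $\|N\|>0$. Let $P$ be a closed hyperbolic manifold, and put $M=P\#(S^1\times S^2)$. Then $\|M\|=\|P\|$. By Theorem \ref{degrees} there is a map $f\colon\wt N\to M$ of positive degree for which
$$u=\frac{\deg f\cdot\vol P}{[\wt N:N]}$$
is as close to $\mu_3\|N\|$ as we wish.

Let $k$ be a prime which does not divide $\deg f$. Let $M_k$ be the $k$-fold cyclic cover of $M$ dual to the non-separating sphere. It is the connected sum of $S^1\times S^2$ and $k$ copies of $P$. The index of $f_*\pi_1\wt N$ divides $\deg f$, so $M_k$ pulls back to a connected $k$-fold cover $\wt N_k$ of $\wt N$. The lifted map $\wt N_k\to M_k$ has degree $\deg f$.

For $0\le j\le k$, pinching gives a map $M_k\to P$ of degree $j$. Pull back the holonomy of $P$ to a representation $\rho$ of $\pi_1\wt N_k$. Then
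$$\frac{\vol(\wt N_k,\rho)}{[\wt N_k:N]}=\frac jk\,u.$$
As $k$ can be arbitrarily large, these numbers are dense in $[0,u]$.
\end{proof}

\end{document}
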